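\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathfrak e}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\sV}{\mathsf V}
\newcommand{\sw}{\mathsf w}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Asymptotic stability and instability of solitary waves of the Euler--Poisson system in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the isothermal Euler--Poisson system on the line, every datum of finite energy has a global entropy solution. We prove that the small solitary waves, and more generally all spectrally stable ones, are orbitally and asymptotically stable among these solutions. Closeness is assumed only at $t=0$ and only in energy. Stability does not extend to the whole branch: at every positive ion temperature, the waves near the extreme one are nonlinearly unstable.
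\end{abstract}

\section{Introduction}

We study the Euler--Poisson system for ions,
\begin{equation}\label{EP}
\partial_t\rho+\partial_xm=0,\qquad \partial_tm+\partial_x(\rho u^2+K\rho)=-\rho\,\partial_x\phi,\qquad -\partial_x^2\phi+e^\phi=\rho,
\end{equation}
on $\R_+\times\R$. Here $\rho=1+n\ge0$ is the density, $u$ the velocity, $m=\rho u$, $\phi$ the potential, and $K=k^2>0$. We write $U=(\rho,m)$. The state at infinity is $U_\infty=(1,0)$.

Smooth solitary waves $S_c(x-ct)$ exist for $\sV:=\sqrt{1+K}<c<c_K$, see \cite{CDMS,BK19}. They are small near $\sV$, and their crest becomes sonic as $c\to c_K$. Bae and Kwon \cite{BK22} proved that the small waves are linearly stable. Bae, Cuccagna and Maeda \cite{BCM} proved that a global $H^1$ solution, \emph{assumed} to stay $H^1$-close to a small wave for all times, converges locally to a wave. Nonlinear stability itself was left open, see also \cite{RS}. Small smooth data can produce singularities \cite{BCK}, and the natural Lyapunov functional is strongly indefinite. For large waves, an instability criterion is derived and examined numerically in \cite[Sect.~7]{BK22}, and \cite{HS} gives numerical evidence of instability when $K=0$.

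The purpose of this paper is to remove the a priori assumption of \cite{BCM}, allowing shocks and vacuum, and to show that stability fails at the other end of the branch.

\subsection{Main results}

Let $U,\bar U$ have potentials $\phi,\bar\phi\in H^1$, with $\bar\rho>0$, and put $\psi=\phi-\bar\phi$. The relative energy is $\E(U|\bar U)=\int\e\,dx$, where
\begin{align*}
\eta(U|\bar U)&=\tfrac12\rho(u-\bar u)^2+K\big(\rho\log(\rho/\bar\rho)-\rho+\bar\rho\big),\\
\e(U|\bar U)&=\eta(U|\bar U)+\tfrac12\psi_x^2+e^{\bar\phi}\big((\psi-1)e^\psi+1\big).
\end{align*}
We set $E_F(U)=\int\eta(U|U_\infty)dx$ and $E(U)=\E(U|U_\infty)$, and say that $U$ has finite energy if $E_F(U)<\infty$. The distance to an orbit is
\[
d_c(U)=\inf_{x_0\in\R}\E\big(U|S_c(\cdot-x_0)\big)^{1/2}.
\]
For $|\gamma|<1$ we use the convex entropies of Huang and Wang \cite{HW},
\[
\eta_\gamma(U)=\exp\big(\alpha(\log\rho+\gamma u/k)\big),\qquad \alpha=(1-\gamma^2)^{-1}.
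\]

\begin{definition}\label{def:sol}
An \emph{entropy solution} with datum $U_0$ is a map $U\in C([0,\infty),\mathcal D'(\R))$ with $U(0)=U_0$ such that:

(i) $E_F(U(t))$ is locally bounded and tends to $E_F(U_0)$ as $t\to0$;

(ii) $\log\rho+|u|/k$ is bounded above on $[t_1,t_2]\times\R$ whenever $0<t_1<t_2$;

(iii) in $\mathcal D'((0,\infty)\times\R)$ we have \eqref{EP} and, for all $|\gamma|<1$,
\begin{equation}\label{ent}
\partial_t\eta_\gamma+\partial_x\big((u+\gamma k)\eta_\gamma\big)\le-\alpha\gamma k^{-1}\phi_x\,\eta_\gamma .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:ex}
Every $U_0$ of finite energy has an entropy solution. Every entropy solution satisfies $E(U(t))\le E(U_0)$ and
\begin{equation}\label{Linf}
\log\rho+|u|/k\le C(1+t^{-1}),
\end{equation}
where $C$ depends only on $K$ and on an upper bound for $E(U_0)$.
\end{theorem}

Let $\LL_c$ be the linearized operator \eqref{L} and let $\sigma_c=(1-(c^2-K)^{-1})^{1/2}$. We call $c$ \emph{spectrally stable} if, for some $a\in(0,\sigma_c/4)$, the only eigenvalue of $\LL_c$ in $L^2_a=e^{-ax}L^2$ with $\re\lambda\ge0$ is $0$, with algebraic multiplicity two. By \cite[Proposition 1.2]{BK22} this holds, with $a=\frac14\sqrt{\sV(c-\sV)}$, for all $c$ close enough to $\sV$.

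\begin{theorem}\label{thm:main}
Let $c_0\in(\sV,c_K)$ be spectrally stable, for instance any $c_0$ close to $\sV$, and let $\beta\in(\sV,c_0)$. There are $\delta_0,C>0$ with the following property. For any entropy solution with $\delta:=d_{c_0}(U_0)\le\delta_0$ there are Lipschitz functions $c(t),D(t)$ and a number $c_+$ such that $\e=\e\big(U(t)|S_{c(t)}(\cdot-D(t))\big)$ satisfies
\begin{gather}
\sup_{t\ge0}\Big(\int_\R\e\,dx+|c(t)-c_0|^2\Big)+\sup_{r\in\R}\int_0^\infty\!\!\int_{D(t)+r}^{D(t)+r+1}\e\,dx\,dt\le C\delta^2,\label{main1}\\
\lim_{t\to\infty}\int_{x>\beta t}\e\,dx=0,\qquad \lim_{t\to\infty}c(t)=\operatorname*{ess\,lim}_{t\to\infty}\dot D(t)=c_+.\label{main2}
\end{gather}
\end{theorem}

\begin{theorem}\label{thm:inst}
Let $M(c)=\int n_cu_c\,dx$.

(a) For every $K>0$, $M'(c)\to-\infty$ as $c\to c_K$.

(b) If $M'(c)<0$, then $\LL_c$ has a positive eigenvalue in $L^2$.

(c) If $\LL_c$ has an eigenvalue in $L^2$ with positive real part, then $S_c$ is unstable. Precisely, there are $\epsilon_*>0$ and $f\in\bigcap_sH^s$ such that, for all small $\delta>0$, every entropy solution with datum $S_c+\delta f$ satisfies $d_c(U(t))\ge\epsilon_*$ at some time $t\lesssim|\log\delta|$.

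In particular, all waves with $c$ close enough to $c_K$ are unstable.
\end{theorem}

\begin{remark}
A solution with $U-U_\infty\in C([0,\infty),H^1)$ and $\rho>0$ is an entropy solution, and for it $(c,D)$ is $C^1$. So Theorem \ref{thm:main} contains \cite[Theorem 1.1]{BCM}. We do not prove uniqueness of entropy solutions; the theorems apply to all of them. We also do not decide spectral stability at intermediate speeds, and in particular whether $M'(c)>0$ suffices for it.
\end{remark}

The proof of Theorem \ref{thm:main} keeps the division, used in \cite{BCM}, into virial inequalities in the spirit of Martel and Merle \cite{MaMe} and a smoothing estimate. The virial functionals are built on the relative entropy of Dafermos \cite{Daf}. Weighted energy densities were used for this purpose by Mizumachi \cite{Miz} for lattices, and by Maeda and Mizumachi \cite{MM} for small solutions of \eqref{EP}. Our smoothing estimate needs only the exponentially weighted linear theory of \cite{PW94,BK22}, and no Jost functions.

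The virial inequalities fail where the fluid overtakes the wave, and small energy does not exclude this at $t=0$. Proposition \ref{prop:max} shows that such regions disappear in a short time. It is a maximum principle for a Riemann invariant corrected by a primitive of the energy. A correction of this kind was used by Tsuge \cite{Tsu} to construct decaying solutions of isentropic gas dynamics. Global weak solutions of \eqref{EP} were first obtained by Cordier and Peng \cite{CP} with Glimm's scheme.

Part (b) of Theorem \ref{thm:inst} is a criterion of the type of \cite{PW92} and \cite[Sect.~7]{BK22}, and (c) uses a bootstrap like that of \cite{BGS}. The divergence in (a) is only logarithmic, so it is hard to see numerically. A similar loss of stability near the peaked wave occurs for the Fornberg--Whitham equation \cite{DLL}.

\section{Notation}

\begin{enumerate}
\item Dots and primes denote time and space derivatives, except that $M'=dM/dc$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing, $\|f\|_{H^s_a}=\|e^{ax}f\|_{H^s}$, and $r^+=\max(r,0)$.

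\item Given $U$ and $\bar U$, we set $V=(\nu,\mu)=U-\bar U$, $v=u-\bar u$, $\ell=\log(\rho/\bar\rho)$, and
\[
q=u\eta+K\nu v=\bar u\eta+\rho v(\tfrac12v^2+K\ell).
\]
On the vacuum $m=0$, and we put $v=0$. Note that $\mu=\rho v+\bar u\nu$.

\item For reference states in a compact subset of $\{\bar\rho>0\}$,
\begin{equation}\label{elem}
\rho\lesssim1+\eta,\quad |V|+\rho|v|\lesssim\sqrt\eta+\eta,\quad \eta(U|\bar U_2)\lesssim\eta(U|\bar U_1)+|\bar U_1-\bar U_2|^2 .
\end{equation}
Where $\rho\lesssim1$ we have $|V|\lesssim\sqrt\eta$. Where the bound (ii) holds, $\eta$ is bounded and $|q|\lesssim\eta$.

\item Finite energy gives $\rho-1\in L^1+L^2\subset H^{-1}$. As in \cite[Remark 1.2]{BCM}, $\phi$ is the unique minimizer of $\int\frac12\phi'^2+e^\phi-1-\phi-(\rho-1)\phi$. Coercivity follows from $\|\phi\|_{H^1}\lesssim1+(\int\phi'^2+\min(|\phi|,\phi^2))^{5/6}$. Thus $\phi$ depends smoothly on $\rho-1\in H^{-1}$, and is bounded in $H^1\cap W^{1,\infty}$ in terms of $E_F$. Since $-\psi''+h\psi=\nu$ with $h\sim1$, for bounded energies we have
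\begin{equation}\label{psi}
\|\psi\|_{H^1\cap W^{1,\infty}}^2\lesssim\textstyle\int\eta\sim\E,\qquad \e\sim\eta+\psi^2+\psi'^2 .
\end{equation}

\item A weight $\omega>0$ is \emph{admissible} if $|\omega'|\le\frac34\omega$ and $|\omega^{(j)}|\lesssim\omega$ for all $j$. For bounded energies, \eqref{elem} gives $\|\omega V\|_{H^{-1}}\lesssim\|\omega\sqrt\e\|$.
\end{enumerate}

\section{Solitary waves, linearization and modulation}

\subsection{Solitary waves}

We recall the following from \cite[Sect.~2]{BK22}. Put
\[
\Phi(\rho,c)=\tfrac{c^2}2(1-\rho^{-2})-K\log\rho,\qquad g(\rho,c)=c^2/\rho+K\rho+e^{\Phi}-c^2-K-1 .
\]
The functions $n_c,u_c,\phi_c$ are positive, even and strictly decreasing on $\R_+$, and
\begin{equation}\label{wave}
\rho_c(c-u_c)=c,\quad \phi_c=\Phi(\rho_c,c),\quad \tfrac12\phi_c'^2=g(\rho_c,c),\quad \min(c-u_c)>k .
\end{equation}
The crest value $\rho_c(0)$ is the unique zero of $g(\cdot,c)$ in $(1,c/k)$, and $c_K>\sV$ is the solution of $g(c/k,c)=0$. The wave is a homoclinic orbit of a planar saddle with eigenvalues $\pm\sigma_c$, which depends smoothly on $c$. Hence $S_c-U_\infty$, $\phi_c$ and their derivatives in $(x,c)$ decay at any exponential rate below $\sigma_c$, locally uniformly in $c$.

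Given $c_0$, we fix $0<a<b<\sigma_{c_0}/4$. If $c_0$ is spectrally stable, $a$ is the exponent in that definition. All these profiles are then $O(e^{-4b|x|})$ for $c$ near $c_0$. Moreover
\begin{equation}\label{Vb}
\sV_b:=\big(K+(1-3b^2)^{-2}\big)^{1/2}<c_0 ,
\end{equation}
because $(1-3b^2)^2>1-\sigma_{c_0}^2$.

\subsection{Relative energy}

Let $\bar U$ be either $U_\infty$ or $S_{c(t)}(y)$, where $y=x-D(t)$ and $(c,D)$ is Lipschitz. In the second case put
\[
p=|\dot c|+|\dot D-c|,\qquad (r_1,r_2)=\big(\dot c\,\partial_c-(\dot D-c)\partial_y\big)(n_c,u_c).
\]
These $r_j$ are the errors in the equations for $\bar\rho$ and $\bar u$. In the first case $r_j=0$.

\begin{lemma}
An entropy solution satisfies, for $t>0$,
\begin{align}
\partial_t\eta+\partial_xq&\le\mathcal S:=-\rho v^2\bar u_x-\rho v\psi_x-\rho vr_2-K\nu r_1/\bar\rho,\label{rel1}\\
\partial_t\e+\partial_x(q+\psi Z)&\le\mathcal R:=\mathcal S+\mu\psi_x-r_1\psi-\bar\phi_te^{\bar\phi}(e^\psi-1-\psi),\label{rel2}
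\end{align}
where $Z=\mu-\psi_{xt}\in H^1$ solves
\begin{equation}\label{Z}
Z-(e^{-\phi}Z_x)_x=\mu+f_x,\qquad f=e^{-\phi}r_1+\bar\phi_t(1-e^{-\psi}).
\end{equation}
\end{lemma}

\begin{proof}
On the sets in (ii) we have, uniformly,
\[
\eta_\gamma=\rho+\gamma m/k+\gamma^2(\rho u^2/2K+\rho\log\rho)+O(\gamma^3),
\]
and similarly for the flux. Subtract the equations for $\rho$ and $m$ from \eqref{ent}, divide by $\gamma^2$ and let $\gamma\to0$. This gives \eqref{rel1} for $\bar U=U_\infty$. The difference $\eta(U|\bar U)-\eta(U|U_\infty)$ is affine in $U$ with Lipschitz coefficients. So the general case follows from \eqref{EP} by the same computation as for smooth solutions.

By (ii), $\nu_t=-\mu_x-r_1$ is locally bounded in $H^{-1}$ for $t>0$, so $\psi_t$ is locally bounded in $H^1$. Differentiating $-\psi''+e^{\bar\phi}(e^\psi-1)=\nu$ in time gives $\psi_t=-e^{-\phi}Z_x-f$, and hence \eqref{Z}. It also gives
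\[
\psi\nu_t=\partial_t(\e-\eta)-(\psi\psi_{xt})_x+\bar\phi_te^{\bar\phi}(e^\psi-1-\psi).
\]
Combining this with \eqref{rel1} gives \eqref{rel2}.
\end{proof}

Since $\mu-\rho v=\bar u\nu$, for a modulated wave with $p\lesssim1$ and $c$ near $c_0$ we get
\begin{equation}\label{R}
|\mathcal R|\lesssim e^{-4b|y|}(\e+p^2),\qquad \|\mathcal S\|_{L^1}\lesssim\E+p^2 .
\end{equation}

By (i) and the conservative form \eqref{cons} below, $U-U_\infty$ is locally Lipschitz in $H^{-2}$. It is locally bounded in $H^{-3/4}$, hence continuous in $H^{-1}$. So $\int w\e\,dx$ is lower semicontinuous in $t$ for our weights $w\ge0$, and our differential inequalities can be integrated from almost any $s$ to any $t>s$. Also $\E(U|\bar U)-E_F(U)$ is continuous in $t$. Thus, for $w=1$, the exceptional times $s$ do not depend on $\bar U$, and $s=0$ is allowed by (i).

Taking $\bar U=U_\infty$, for which $\mathcal R=0$, we find $E(U(t))\le E(U_0)$. Taking an exact wave ($p=0$) and using Gronwall's lemma, we find for $s=0$ and almost every $s>0$
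\begin{equation}\label{short}
\E(t)\lesssim\E(s),\qquad d_c(U(t))\lesssim d_c(U(s))\qquad(s\le t\le s+2).
\end{equation}

\subsection{Linearized operator}

Let $G_c=(-\partial^2+e^{\phi_c})^{-1}$. Since $e^{\phi_c}\ge1$, the operator $\omega G_c^{-1}\omega^{-1}$ is coercive on $H^1$ for admissible $\omega$. Therefore
\begin{equation}\label{G}
\|\omega G_cf\|_{H^{s+2}}\lesssim\|\omega f\|_{H^s},\qquad s=-2,-1,0 .
\end{equation}
In the variables $(n,u)$ the linearized operator is
\begin{equation}\label{L}
\LL_c=-\partial\begin{pmatrix}u_c-c&\rho_c\\K/\rho_c+G_c&u_c-c\end{pmatrix}.
\end{equation}
For $\xi_1=(n_c,u_c)'$ and $\xi_2=\partial_c(n_c,u_c)$ we have $\LL_c\xi_1=0$, $\LL_c\xi_2=-\xi_1$ and $\LL_c^*(u_c,n_c)=0$.

The system \eqref{EP} can be written as
\begin{equation}\label{cons}
U_t+F(U)_x=0,\qquad F(U)=\big(m,\ \rho u^2+K\rho+e^\phi-\tfrac12\phi_x^2\big).
\end{equation}
Its linearization $\A_c=\partial(c-F'(S_c))$ is conjugate to $\LL_c$ by the map $(\nu,v)\mapsto(\nu,u_c\nu+\rho_cv)$. In the variable $y$, the error $V$ satisfies
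\begin{equation}\label{V}
\dot V=\A_cV+(\dot D-c)(S_c+V)'-\dot c\,\partial_cS_c-(0,\mathcal N)',
\end{equation}
where
\[
\mathcal N=\rho v^2-\tfrac12\psi'^2+\Pi-(e^{\phi_c}-\phi_c'\partial)G_c\Pi,\qquad \Pi=e^{\phi_c}(e^\psi-1-\psi).
\]
By \eqref{G} and $L^1\subset H^{-1}$, for admissible $\omega$,
\begin{equation}\label{N}
\|\omega\mathcal N\|_{H^{-1}}\lesssim\textstyle\int\omega\e\le\E^{1/2}\|\omega\sqrt\e\| .
\end{equation}
The following is proved in \S\ref{sec:lin}.

\begin{proposition}\label{prop:lin}
Let $c$ be spectrally stable. Let $P$ be the spectral projection of $\A_c$ onto $\operatorname{span}(S_c',\partial_cS_c)$, and $Q=1-P$. Then $M'(c)\ne0$, and $e^{t\A_c}Q$ decays exponentially in $H^{-2}_a$.
\end{proposition}

\subsection{Modulation}

Let $\zeta_1[c]=S_c'$ and $\zeta_2[c]=(u_c(c-u_c),u_c)$, so that $\A_c^*\zeta_2=0$. The pairings of $S_c',\partial_cS_c$ with $\zeta_1,\zeta_2$ form the matrix $\operatorname{diag}(\|S_c'\|^2,cM'(c))$. We set
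\[
\X=\int\sech^2(ay)\,\e\,dy,\qquad \Y=\|\sech(ay)V\|_{H^{-2}}\lesssim\X^{1/2}.
\]

\begin{lemma}\label{lem:mod}
Let $M'(c_0)\ne0$, and let $d_{c_0}(U(t))$ be small on $[0,T]$. Then there is a Lipschitz pair $(c,D)$ such that $\langle V,\zeta_j[c]\rangle=0$ for $j=1,2$, and
\begin{equation}\label{mod}
\E^{1/2}+|c-c_0|\sim d_{c_0}(U),\qquad p\lesssim\Y+\X,\qquad|\dot c|\lesssim\X .
\end{equation}
\end{lemma}

\begin{proof}
The implicit function theorem, for $U-U_\infty\in H^{-2}$, gives $(c,D)$. Together with \eqref{elem} it gives the first estimate. Differentiating the orthogonality conditions and using \eqref{V},
\[
(\dot D-c)\langle S_c'+V',\zeta_j\rangle-\dot c\big(\langle\partial_cS_c,\zeta_j\rangle-\langle V,\partial_c\zeta_j\rangle\big)=-\langle V,\A_c^*\zeta_j\rangle-\langle(0,\mathcal N),\zeta_j'\rangle .
\]
The right side is $O(\Y+\X)$ by \eqref{N}, which bounds $p$. For $j=2$ it is $O(\X)$, so $|\dot c|\lesssim\X+p\Y\lesssim\X$.
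\end{proof}

\section{Main estimates}

Theorem \ref{thm:main} rests on the following proposition.

\begin{proposition}\label{prop:cont}
Let $c_0$ be spectrally stable. There are $\epsilon,C>0$ such that, if $T\ge2$ and $d_{c_0}(U(t))\le\epsilon$ on $[0,T]$, then \eqref{main1} holds with time restricted to $[0,T]$.
\end{proposition}

By Lemma \ref{lem:mod}, its hypothesis implies
\begin{equation}\label{H}
\E^{1/2}+|c-c_0|+p\lesssim\epsilon\quad\text{on }[0,T].
\end{equation}
We split the proof into two lemmas, proved in \S\ref{sec:vir} and \S\ref{sec:smooth}. The first uses only \eqref{H}, and holds for any $c_0\in(\sV,c_K)$.

\begin{lemma}[Virial inequalities]\label{lem:vir}
Assume \eqref{H} with $\epsilon$ small. The following hold on $(1,T)$, for some $\theta>0$.

(a) There is a weight $w_0(y)\sim1$ such that
\[
\frac d{dt}\int w_0\e+\theta\X\lesssim\Y^2+p^2.
\]

(b) Fix $b_1\in(0,b]$ and $\beta_1>\sV_{b_1}$, on which $\epsilon$ and $\theta$ may depend. If $x_1(t)$ is Lipschitz with $\dot x_1\ge\beta_1$, and $w=1+\tanh(b_1(x-x_1(t)))$, then
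\[
\frac d{dt}\int w\e+\theta\int w_x\e\lesssim\int we^{-4b|y|}(\e+p^2).
\]
\end{lemma}

\begin{lemma}[Smoothing inequality]\label{lem:smooth}
Under the hypotheses of Proposition \ref{prop:cont}, let $\mathbf X=\int_0^T\X dt$ and suppose that
\begin{equation}\label{far}
\int_0^T\!\!\int_r^{r+1}\e\,dy\,dt\lesssim\delta^2+e^{-2br^+}\mathbf X\qquad\text{for all }r\in\R .
\end{equation}
Then, for $R\ge1$,
\[
\int_0^T\Y^2dt\lesssim C_R\delta^2+(o_R(1)+\epsilon^2)\mathbf X .
\]
Here $o_R(1)\to0$ as $R\to\infty$, and the implicit constant is independent of $R$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cont} assuming the lemmas]
By \eqref{short} and \eqref{mod}, $\E\lesssim\delta^2$ on $[0,2]$. Apply Lemma \ref{lem:vir}(b) with $b_1=b$ and $x_1=D+r$, which is allowed by \eqref{Vb}. Since $w\le2\min(1,e^{2b(y-r)})$ and $p^2\lesssim\X$, the right side is $O(e^{-2br^+}\X)$. Integration in time gives \eqref{far}. Lemma \ref{lem:vir}(a), \eqref{mod} and Lemma \ref{lem:smooth} now give
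\[
\sup_{[0,T]}\E+\mathbf X\lesssim\delta^2+\int_0^T\Y^2dt+\epsilon^2\mathbf X\lesssim C_R\delta^2+(o_R(1)+\epsilon^2)\mathbf X .
\]
Choose $R$ large and then $\epsilon$ small, so that the last term is absorbed. Finally $|c(t)-c_0|\lesssim\delta+\mathbf X\lesssim\delta$ by \eqref{mod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For small $\delta$, the hypothesis of Proposition \ref{prop:cont} holds for $T=2$ by \eqref{short}. If it holds for $T$, then $d_{c_0}(U)\lesssim\delta$ on $[0,T]$, so it holds for $T+1$ by \eqref{short}. This proves \eqref{main1}. In particular $\X\in L^1(\R_+)$, and $c(t)$ converges by \eqref{mod}.

Choose $b_1$ and $\beta_1$ with $\sV_{b_1}<\beta_1<\beta$, and apply Lemma \ref{lem:vir}(b) with $x_1=x_0+\beta_1t$. For almost every $s>1$,
\[
\limsup_{t\to\infty}\int_{x>\beta t}\e(t)\,dx\le\int w\e(s)\,dx+C\int_s^\infty\X dt .
\]
Let $x_0\to\infty$, and then $s\to\infty$. This gives the first limit in \eqref{main2}. Since $D(t)-\beta t\to\infty$, it follows that $\X\to0$, and so $p\to0$.
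\end{proof}

\section{A maximum principle for the Riemann invariants}\label{sec:max}

\begin{proposition}\label{prop:max}
Let $U$ be an entropy solution and let $\bar U$ be as in \eqref{rel1}. Suppose that on $(0,T)$
\[
|\log\bar\rho|+|\bar u|+|\nabla_{t,x}\bar U|+|\phi_x|\le B,\qquad\|\eta(t)\|_{L^1}+\|\mathcal S(t)\|_{L^1}\le\varepsilon .
\]
For each $\kappa_0>0$ there is $\theta=\theta(K,B,\kappa_0)>0$ such that, if $\kappa\ge\max(\kappa_0,\varepsilon/\theta)$, then
\[
\ell+|v|/k\le2\kappa\qquad\text{a.e. for }\varepsilon/(\theta\kappa)<t<T .
\]
\end{proposition}

Taking $\bar U=U_\infty$ and $\kappa_0=1$ gives \eqref{Linf}.

\begin{proof}
By the symmetry $(x,u)\mapsto(-x,-u)$ it suffices to bound $\sw_1$, where $\sw_\gamma=\ell+\gamma v/k$. Put
\[
\Theta_\gamma=(u+\gamma k)\eta-q=\gamma k\eta-K\nu v .
\]

\emph{Step 1.} We claim that there is $\vartheta=\vartheta(K,B,\kappa_0)>0$ such that, for $\gamma$ close to $1$,
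\begin{equation}\label{Theta}
\Theta_\gamma\ge\vartheta(1+|v|+\sw_\gamma)\qquad\text{where }\sw_\gamma\ge\kappa_0 .
\end{equation}
By scaling, let $K=\bar\rho=1$. On this set $\eta+|\nu v|\gtrsim1+|v|+\sw_\gamma$. Indeed, for $\rho\le\frac12$ we have $\eta\gtrsim1$ and $2|\nu v|\ge|v|\ge\sw_\gamma$. For $\rho\ge\frac12$ we have $\eta\gtrsim v^2+\ell^2$.

This proves the claim if $\nu v\le0$. Otherwise $v,\ell>0$. For $\ell>0$ we have $\nu^2/(2\rho)<\rho\ell-\nu$, and so
\[
\nu v\le\tfrac12\rho v^2+\nu^2/(2\rho)<\eta .
\]
The ratio $\nu v/\eta$ tends to $0$ at infinity in $\{v,\ell\ge0,\ v+\ell\ge\kappa_0\}$. Hence its supremum there is less than $1$, and \eqref{Theta} follows.

\emph{Step 2.} Suppose that $\sw_1\le4\kappa$ on $(s,s')\times\R$, where $0<s<s'<T$. Below, $C'$ may depend on $\kappa$, $\varepsilon$ and the bound (ii) on $[s,s']$, but not on $\gamma$. Set
\[
\mathcal F=\int_x^\infty\eta\,dx',\qquad L=\kappa/\varepsilon,\qquad\Psi=\sech(x)\,e^{\alpha(\sw_\gamma+L\mathcal F)} .
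\]
Then $0\le L\mathcal F\le\kappa$, $\mathcal F_x=-\eta$, and $\mathcal F_t\le q+\varepsilon$ by \eqref{rel1}. Multiply \eqref{ent} by $\sech(x)\eta_\gamma(\bar U)^{-1}e^{\alpha L\mathcal F}$, with $\mathcal F$ first mollified. The mollifications of $\eta$ and $q$ converge boundedly a.e., so in the limit
\[
\Psi_t+\big((u+\gamma k)\Psi\big)_x\le\alpha\Psi\big[\kappa-L\Theta_\gamma+C_B(1+|v|)\big].
\]
Take $\theta=\vartheta/(12+C_B)$, so that $L\vartheta\ge12+C_B$. Where $\sw_\gamma\ge\kappa$, the bracket is at most $-L\vartheta\kappa/2$ by \eqref{Theta}.

Where $\sw_\gamma<\kappa$ we use (ii). It gives $|\Theta_\gamma|\le C'(1+|v|)$ and $\sw_\gamma\le C'+(1-\gamma)\ell$, whence $1+|v|\le C'\alpha(1+|\sw_\gamma|)$. So on this set $\Psi(1+|v|)\le C'\alpha e^{2\alpha\kappa}\sech x$. Therefore $I=\int\Psi\,dx$ satisfies
\[
\dot I\le-\alpha\frac{\vartheta\kappa^2}{2\varepsilon}I+C'\alpha^2e^{2\alpha\kappa}.
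\]
Also $\sw_\gamma=\gamma\sw_1+(1-\gamma)\ell\le4\kappa+C'/\alpha$, so $I\le C'e^{5\alpha\kappa}$. It follows that $I(t)\le C'\alpha^2e^{2\alpha\kappa}$ for almost every $t>s+6\varepsilon/(\vartheta\kappa)$. Letting $\gamma\to1$, that is $\alpha\to\infty$, we conclude that $\sw_1\le2\kappa$ a.e. for such $t$.

\emph{Step 3.} By (ii), the hypothesis of Step 2 holds with $2^J\kappa$ in place of $\kappa$, for some $J$. Apply Step 2 at the levels $2^J\kappa,\dots,2\kappa,\kappa$ in turn. The total waiting time is at most $12\varepsilon/(\vartheta\kappa)\le\varepsilon/(\theta\kappa)$, whatever $J$ is. Let $s\to0$ and $s'\to T$.
\end{proof}

\section{Virial inequalities: proof of Lemma \ref{lem:vir}}\label{sec:vir}

Fix a small $\kappa\in(0,1)$. By \eqref{H}, \eqref{R} and Proposition \ref{prop:max}, for $\epsilon$ small we have
\begin{equation}\label{kappa}
\ell+|v|/k\le\kappa\qquad\text{on }(1,T)\times\R .
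\end{equation}

\begin{lemma}
Under \eqref{kappa}, for any $\lambda\ge k$,
\begin{equation}\label{flux}
q-\bar u\eta\le k\kappa\eta+\frac K{2\lambda}\rho v^2+\lambda K(\rho\ell-\nu).
\end{equation}
In particular $q\le(\bar u+k+k\kappa)\eta$.
\end{lemma}

\begin{proof}
Normalize $K=\bar\rho=1$ and $\bar u=0$. Then $q=\rho v(v^2/2+\ell)$ and $\rho\ell-\nu=\rho(e^{-\ell}-1+\ell)$.

If $v,\ell\ge0$, then $v\le\kappa$ and $q=v\eta+\nu v$. We use $\nu v\le\rho v^2/(2\lambda)+\lambda\nu^2/(2\rho)$ and $\nu^2/(2\rho)\le\rho\ell-\nu$. If $v<0\le\ell$, then $q\le0$.

Now let $\ell=-s<0$. If $v<0$, then $q/\rho\le|v|s\le v^2/(2\lambda)+\lambda s^2/2$, and $s^2/2\le e^s-1-s$. If $v\ge0$, then $v\le s+\kappa$, and so
\[
q/\rho-\kappa v^2/2\le sv(v/2-1)\le\tfrac12(s^3-s)^+\le e^s-1-s .
\]
The last step follows from $s^3/3\le(s/2+s^5/120)+(s^2/2+s^4/24)$, which is the arithmetic--geometric mean inequality applied to each bracket.
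\end{proof}

Next let $|\omega'|\le b_1\omega$ with $0<b_1\le b$. Test \eqref{Z} with $\omega^2Z$, and use $2b_1|ZZ'|\le\frac12Z'^2+2b_1^2Z^2$ and $e^{-\phi}\le\frac54$. This gives
\[
(1-3b_1^2)\|\omega Z\|^2\le\|\omega\mu\|\|\omega Z\|+C\|\omega f\|^2 .
\]
We have $\mu=\rho v+\bar u\nu$, $\rho\le e^\kappa\bar\rho$ and $|f|\lesssim e^{-4b|y|}(p+|\psi|)$. Hence
\begin{equation}\label{Zest}
\|\omega Z\|\le\frac{e^{\kappa/2}}{1-3b_1^2}\|\omega\sqrt\rho\,v\|+C\mathcal Q^{1/2},\qquad\mathcal Q=\int\omega^2e^{-4b|y|}(\e+p^2).
\end{equation}

\emph{Proof of (b).} By \eqref{rel2},
\[
\frac d{dt}\int w\e\le\int w_x(q+\psi Z-\beta_1\e)+\int w\mathcal R .
\]
Take $\omega^2=w_x$ and $\lambda=\sV_{b_1}$. By \eqref{Zest},
\[
\int w_x\psi Z\le\frac{\lambda+\kappa}2\|\omega\psi\|^2+\frac{e^\kappa(\lambda^2-K)}{2\lambda}\int w_x\rho v^2+C_\kappa\mathcal Q .
\]
Add \eqref{flux}, and use $\psi^2/2\le(1+C\epsilon)(\e-\eta)$. We get
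\[
\int w_x(q+\psi Z)\le(\lambda+C\kappa+C\epsilon)\int w_x\e+C_\kappa\mathcal Q .
\]
Since $\beta_1>\lambda$ and $w_x\lesssim w$, the claim follows from \eqref{R} for $\kappa$ and $\epsilon$ small.

\emph{Proof of (a).} Take $w_0=e^{N\tanh(ay)}$, so that $w_0'=Na\sech^2(ay)w_0$. By \eqref{wave} and \eqref{flux}, $q-\dot D\e\le-2\theta_1\e$ for a fixed $\theta_1>0$. By \eqref{R}, for $N$ large,
\[
\int w_0\mathcal R\le\theta_1\int w_0'\e+C_Np^2 .
\]
From $\psi=G_c\nu-G_c\Pi$, \eqref{G} and $\|\psi\|_{L^\infty}\lesssim\epsilon$, we get $\|\sech(ay)\psi\|\lesssim\Y$. With \eqref{Zest} this gives $|\int w_0'\psi Z|\lesssim_N\Y(\X^{1/2}+p)$. Insert these bounds in \eqref{rel2} and use Young's inequality. \qed

\section{Dispersion for the linearized equation}\label{sec:lin}

For $\tau\in[0,1]$, let $\LL^\tau$ be $\LL_c$ with $G_c$ replaced by $\tau G_c$. It is a bounded perturbation of a symmetrizable first order operator with invertible leading matrix. So it generates a group on $L^2_a$, and the domain of its $j$-th power is $H^j_a$. The same is true of its adjoint on $L^2_{-a}$. Consequently, bounds for the group on $L^2_a$ carry over to $H^{-2}_a$.

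\begin{lemma}\label{lem:qc}
Let $c\in(\sV,c_K)$ and $0\le a<b<\sigma_c/4$. There are $\theta>0$ and a compact operator $\mathcal C$ on $L^2_a$, with $\mathcal C=0$ if $\tau=0$, such that $\|e^{t(\LL^\tau-\mathcal C)}\|\lesssim e^{-\theta at}$ for $t\ge0$.
\end{lemma}

\begin{proof}
Let $G=(1-\partial^2)^{-1}$. Since $\partial(G_c-G)$ is compact, we may replace $G_c$ by $G$. For a real solution $(\nu,v)$ of the linear equation put $\psi=G\nu$, $\mu=\rho_cv+u_c\nu$, and
\[
e_1=\tfrac12(\rho_cv^2+K\nu^2/\rho_c),\qquad e_2=\tfrac12(\psi'^2+\psi^2),\qquad w=e^{2ay+N\tanh(by)} .
\]
Then $I=\int w(e_1+\tau e_2)$ is the square of an equivalent Hilbert norm. Using $\rho_c(c-u_c)=c$, we compute
\[
\dot I=\int w'\big(K\nu v-(c-u_c)e_1+\tau\psi G\mu-c\tau e_2\big)+\int w(\tau u_c\nu\psi'-\rho_cu_c'v^2).
\]
Here $w'=(2a+Nb\sech^2(by))w$. We work modulo compact quadratic forms, all of which carry a factor $\tau$. Any term containing $\psi$ or $\psi'$ and a decaying coefficient is compact. So is the error in replacing $G\mu$ by $Gv$. Since $[e^{N\tanh(by)/2},G]$ is compact, we also have $\int w(Gv)^2\le(1-a^2)^{-2}\int wv^2$ modulo compact forms. Young's inequality, as in \S\ref{sec:vir}, then gives
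\[
\dot I\le-2a(c-\sV_a)I-\big(Nb\min(c-u_c-k)-C\big)\int\sech^2(by)we_1+\text{compact},
\]
with $C$ independent of $N$. Take $N$ large.
\end{proof}

The difference $e^{t\LL_c}-e^{t(\LL_c-\mathcal C)}$ is compact, so the essential growth bound of $e^{t\LL_c}$ is at most $-\theta a$. By \cite[Corollary IV.2.11]{EN}, for any $\lambda_0>-\theta a$ the spectrum in $\{\re\lambda\ge\lambda_0\}$ consists of finitely many eigenvalues of finite multiplicity. Moreover, the growth bound is the larger of the spectral bound and the essential growth bound.

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Applying the above on the range of $Q$ gives the exponential decay. Since $\A_c^*\zeta_2=0$, the function $\zeta_2$ annihilates the range of $Q$. It also annihilates $S_c'$. As $\zeta_2\neq0$, we must have $cM'(c)=\langle\partial_cS_c,\zeta_2\rangle\ne0$.
\end{proof}

\section{Smoothing: proof of Lemma \ref{lem:smooth}}\label{sec:smooth}

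Write $\A=\A_{c_0}$, $S=S_{c_0}$ and $\partial_cS=\partial_cS_c|_{c=c_0}$. Set
\[
\chi=(1+e^{2a(y-R)})^{-1},\qquad W=\chi V,\qquad\omega_1=e^{ay}\chi,\qquad\omega_2=e^{ay}|\chi'| .
\]
Both weights are admissible, uniformly in $R$. By \eqref{V},
\[
\dot W=\A W+(\dot D-c)\chi S'-\dot c\,\chi\partial_cS+[\chi,\A]V+\chi\mathcal G,
\]
where
\[
\mathcal G=(\A_c-\A)V+(\dot D-c)(V+S_c-S)'-\dot c(\partial_cS_c-\partial_cS)-(0,\mathcal N)' .
\]
By \eqref{H}, \eqref{G} and \eqref{N},
\[
\|\chi\mathcal G\|_{H^{-2}_a}\lesssim\epsilon(\|\omega_1\sqrt\e\|+p).
\]
From $[\chi,G_c]=-G_c(\chi''+2\chi'\partial)G_c$ and \eqref{G},
\[
\|[\chi,\A]V\|_{H^{-2}_a}\lesssim\|\omega_2V\|_{H^{-1}}\lesssim\|\omega_2\sqrt\e\| .
\]
Since $QS'=Q\partial_cS=0$, the functions $Q\chi S'$ and $Q\chi\partial_cS$ are $o_R(1)$ in $L^2_a$.

The function $e^{2ay-2by^+}$ is integrable, because $b>a>0$. Also $\chi'\to0$ boundedly as $R\to\infty$. So \eqref{far} gives
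\[
\int_0^T\|\omega_1\sqrt\e\|^2dt\lesssim C_R\delta^2+\mathbf X,\qquad\int_0^T\|\omega_2\sqrt\e\|^2dt\lesssim C_R\delta^2+o_R(1)\mathbf X .
\]
We have $\|W(0)\|_{H^{-2}_a}^2\le C_R\delta^2$ and $p^2\lesssim\X$. Duhamel's formula and Proposition \ref{prop:lin} now yield
\[
\int_0^T\|QW\|^2_{H^{-2}_a}dt\lesssim C_R\delta^2+(o_R(1)+\epsilon^2)\mathbf X .
\]
The orthogonality conditions give $|\langle W,\zeta_j[c_0]\rangle|\lesssim(o_R(1)+\epsilon)\X^{1/2}$. The two functionals $\zeta_j[c_0]$ are bounded on $H^{-2}_a$ and independent on the range of $P$. Hence $W$ satisfies the same bound as $QW$. Finally, $\sech(ay)/\omega_1$ and its derivatives are bounded uniformly in $R\ge1$, so $\Y\lesssim\|W\|_{H^{-2}_a}$. \qed

\section{Instability: proof of Theorem \ref{thm:inst}}

\subsection{The sign of $M'$}

We have $g_\rho=\Phi_\rho(e^\Phi-\rho)$. The function $\Phi_\rho$ is positive on $[1,\rho_s)$ and has a simple zero at $\rho_s=c/k$. By \eqref{wave},
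\[
M(c)=\sqrt2\int_1^{\rho_c(0)}\frac{c(\rho-1)^2}{\rho}\frac{\Phi_\rho}{\sqrt g}\,d\rho .
\]
Let $\Delta(c)=-g(\rho_s,c)$. It is positive for $c<c_K$ and vanishes at $c_K$.

Consider first $c=c_K$. The function $\Phi-\log\rho$ is strictly concave in $\log\rho$, and vanishes at $\rho=1$ with positive slope. Since $g(1)=g(\rho_s)=0$, it changes sign exactly once in $(1,\rho_s)$. So $g>0$ on $(1,\rho_s)$, and at $\rho_s$ we have $\rho>e^\Phi$ and $g_{\rho\rho}>0$.

The equation $g(\rho_s)=0$ reads $e^\Phi=1+K(\rho_s-1)^2$. Hence, at $(\rho_s,c_K)$,
\[
-\frac{d\Delta}{dc}=\partial_cg=c(1-\rho^{-1})\big(e^\Phi(1+\rho^{-1})-2\big)=c(1-\rho^{-1})^2(c^2-K-1)>0 .
\]
Put $h=c(\rho-1)^2/(\rho(\rho-e^\Phi))$. Using $\Phi_\rho(\rho_s)=0$, at the same point we find
\[
h_\rho=-\partial_cg/(\rho-e^\Phi)^2<0 .
\]

Now let $c$ be near $c_K$. By the Morse lemma we can solve $g+\Delta=z^2$ near $\rho_s$ for $\rho=\varrho(z,c)$, with $\varrho$ smooth, $\varrho(0,c)=\rho_s$ and $\varrho_z<0$. Take a cutoff in $\rho$ equal to $1$ near $c_K/k$. The part of $M$ away from this point is $C^1$ up to $c_K$, because $g/(\rho-1)^2$ is smooth and positive there. In the remaining part we use $g$ as the variable of integration. It becomes
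\[
\sqrt2\int_0^\infty\tilde h(\sqrt{g+\Delta},c)\frac{dg}{\sqrt g},
\]
where $\tilde h(z,c)$ is smooth, has small support in $z\ge0$, and equals $h(\varrho(z,c),c)$ near $z=0$. Thus $\tilde h_z(0,c_K)>0$. Differentiating in $c$,
\[
M'(c)=\frac{\tilde h_z(0,c)}{\sqrt2}\frac{d\Delta}{dc}\int_0^1\frac{dg}{\sqrt{g(g+\Delta)}}+O(1)=-(C_K+o(1))\log\frac1{c_K-c},
\]
with $C_K>0$. This proves (a).

\subsection{An unstable eigenvalue}

Fix $a\in(0,\sigma_c/4)$ and work with real functions. Let $\mathsf J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The operator $\partial:H^1_a\to L^2_a$ has the inverse $-\int_y^\infty$. On $H^1_a$ define
\[
\mathcal B(\tau,\lambda)=\mathsf J\partial^{-1}(\lambda-\LL^\tau)=\begin{pmatrix}K/\rho_c+\tau G_c&u_c-c\\u_c-c&\rho_c\end{pmatrix}+\lambda\mathsf J\partial^{-1}
\]
for $(\tau,\lambda)\in[0,1]\times[0,\lambda_1]$. By Lemma \ref{lem:qc}, $\mathcal B$ is Fredholm of index zero, and it is invertible for $\tau=0$. If $\lambda_1$ is large, it is also invertible for $\lambda=\lambda_1$.

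Choose a finite dimensional space $Y$ transversal to the ranges of all these operators. The spaces $\mathcal B^{-1}Y$ form a vector bundle of rank $\dim Y$ over the rectangle, which is necessarily trivial. So
\[
\mathsf d=\det(\mathcal B:\mathcal B^{-1}Y\to Y)
\]
is a continuous real function, which vanishes exactly where $\mathcal B$ is not invertible. Near a point with one dimensional kernel, $\mathsf d$ is a nonvanishing continuous multiple of the Lyapunov--Schmidt reduced function $\mathsf r$. We normalize $\mathsf d>0$ on the sides $\tau=0$ and $\lambda=\lambda_1$.

For $\lambda=0$, a kernel element $(\nu,v)$ corresponds to a solution $\psi=G_c\nu$ of
\[
-\psi''+e^{\phi_c}\psi=\tau\frac{\rho_c}{(c-u_c)^2-K}\,\psi .
\]
Solutions in $L^2_a$ decay at both ends at a rate at least $\sigma_c$. For $\tau=1$ the solution is $\phi_c'$, which has exactly one zero. By Sturm's theory there is exactly one further eigenvalue $\tau_1\in(0,1)$, and both are simple. Since $\mathcal B(\tau,0)$ is symmetric, we can define $\mathsf r$ by pairing with the kernel element. Then at both points
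\[
\partial_\tau\mathsf r=\langle G_c\nu,\nu\rangle>0 .
\]
Hence $\mathsf d(\tau,0)<0$ for $\tau_1<\tau<1$, and $\mathsf d$ has the sign of $\mathsf r$ near $(1,0)$.

We have $\mathcal B(1,\lambda)(\xi_1-\lambda\xi_2)=-\lambda^2\mathsf J\partial^{-1}\xi_2$. Integrating by parts,
\[
\mathsf r(1,\lambda)=-\lambda^2\langle\xi_1,\mathsf J\partial^{-1}\xi_2\rangle+O(\lambda^3)=\lambda^2M'(c)+O(\lambda^3).
\]
If $M'(c)<0$, then $\mathsf d(1,\cdot)$ changes sign in $(0,\lambda_1)$. So $\LL_c$ has an eigenvalue $\lambda>0$ in $L^2_a$.

It remains to see that the eigenfunction is in $L^2$. Repeat the proof of Lemma \ref{lem:qc} for the constant coefficient operator at infinity, with $N=0$. No compact terms occur, so this operator is dissipative on $L^2_{a'}$ for all $a'\in[0,a]$. Hence its eigenvalue equation at $\lambda$ has no solution $e^{zy}$ with $-a\le\re z\le0$. The vector $(\nu,v,\psi,\psi')\in L^2_a$ solves a first order system whose coefficients converge exponentially at infinity. It must therefore decay exponentially at $-\infty$. This proves (b).

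\subsection{Nonlinear instability}

By \S\ref{sec:lin} with $a=0$, the operator $\A_c$ has an eigenvalue $\lambda$ of maximal real part $\Lambda>0$, and $\|e^{t\A_c}\|\lesssim e^{3\Lambda t/2}$ on $H^{-2}$. Let $f_0\in\bigcap_sH^s$ be an eigenfunction, real if $\lambda$ is real. Take $f=\re f_0$, $\bar U=S_c(x-ct)$ and $z(t)=\delta e^{\Lambda t}$.

Suppose that $\E\le Bz^2$ on $[0,T]$, where $T\ge2$, $z(T)\le z_0$, $Bz_0\le1$, and $z_0$ is small. Then \eqref{H} holds with $p=0$. By \eqref{V}, \eqref{N} and Duhamel's formula,
\begin{equation}\label{grow}
\|V(t)-\delta\re(e^{\lambda t}f_0)\|_{H^{-2}}\lesssim\int_0^te^{3\Lambda(t-s)/2}Bz(s)^2ds\lesssim Bz(t)^2 .
\end{equation}
Thus $\Y\lesssim z$. Lemma \ref{lem:vir}(a) and \eqref{short} give $\E\le C_1z^2$ on $[0,T+1]$, with $C_1$ independent of $B$. Fix $B\ge C_1$ large enough to cover $[0,2]$ as well. By induction, \eqref{grow} holds up to the time $T$ at which $z(T)=z_0$.

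The vectors $e^{-\Lambda t}\re(e^{\lambda t}f_0)$ stay at a positive distance from $\R S_c'$ in $H^{-2}$, because $\lambda\neq0$. Since $S_c(\cdot-x_0)-S_c=-x_0S_c'+O(x_0^2)$, we obtain
\[
\inf_{x_0}\|U(T)-S_c(\cdot-x_0)\|_{H^{-2}}\ge c_1z_0-C(1+B)z_0^2 ,\qquad c_1>0 .
\]
The left side is $O(d_c(U(T)))$. Choosing $z_0$ small, independently of $\delta$, proves (c). \qed

\appendix
\section{Appendix: Proof of Theorem \ref{thm:ex}}

The energy inequality and \eqref{Linf} were proved in \S3.2 and \S\ref{sec:max}. For existence we use two results on the isothermal Euler system, that is \eqref{EP} without the force.

\begin{itemize}
\item \emph{Nishida's theorem} \cite{Nis}, see also \cite{PRV}. Let $U_0-U_\infty\in BV\cap L^1$ and $\inf\rho_0>0$. Then there is a global weak solution which satisfies all convex entropy inequalities. Locally in time it is Lipschitz in $L^1$, bounded in $BV$, and bounded away from vacuum. The quantity $\sup(\log\rho+|u|/k)$ does not increase.

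\item \emph{Compactness} \cite{HW}. Suppose that $\log\rho^j+|u^j|/k\le C$, and that for each $|\gamma|<1$ the left side of \eqref{ent}, evaluated at $U^j$, is precompact in $H^{-1}_{loc}$. Then a subsequence of $U^j$ converges a.e.
\end{itemize}

\emph{Step 1.} Let $U_0$ be as in Nishida's theorem, and let $h>0$. Define $U^h$ by solving the Euler system on each interval $[jh,(j+1)h)$, and replacing $m$ by $m-h\rho\phi_x$ at its end. This is well defined, since $\rho-1\in L^1$ implies $\phi_x\in W^{1,1}$.

Fix $T$. As long as $E(U^h)\le E(U_0)+1$, the force $\phi_x$ is bounded, so $\log\rho+|u|/k\le C_T$. Then, within each step, $m$ is bounded in $L^2$ and Lipschitz in $H^{-2}$, while $\phi_x$ is bounded in $H^1$ and Lipschitz in $L^2$. So $\int m\phi_x\,dx$ is uniformly $\frac12$-H\"older in time within each step.

During a step $E_F$ does not increase, and $\frac d{dt}(E-E_F)=\int m\phi_x\,dx$. The replacement changes $E_F$ by $-h\int m\phi_x\,dx+O(h^2)$. Hence $E$ grows by $O(h^{3/2})$ per step. For small $h$ this gives $E(U^h)\le E(U_0)+C_Th^{1/2}$ on $[0,T]$.

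The left side of \eqref{ent} is the sum of a nonpositive measure and of the contribution of the replacements, whose mass is locally bounded. It is also bounded in $W^{-1,\infty}$. So it is locally bounded as a measure, and precompact in $H^{-1}_{loc}$ by Murat's lemma. Along a subsequence, $U^h\to U$ a.e. Since $\|U^h(t)-U^h(s)\|_{H^{-2}}\lesssim|t-s|+h$, the convergence also holds weakly for every $t$. By the Arzel\`a--Ascoli theorem, $\phi^h_x\to\phi_x$ locally uniformly.

For any test function $\zeta$, the variation of $t\mapsto\int\zeta\eta_\gamma(U^h)dx$ is bounded uniformly in $h$. So its Riemann sums differ from its integral by $O(h)$. Approximating $\phi_x$ locally uniformly by smooth functions, we see that the replacement terms converge to the right sides of \eqref{EP} and \eqref{ent}.

By lower semicontinuity, $E(U(t))\le E(U_0)$. Since $E-E_F$ is continuous in time and $E_F$ is lower semicontinuous, (i) holds. Thus $U$ is an entropy solution.

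\emph{Step 2.} Let $U_0$ have finite energy. Define $U_0^j-U_\infty$ by mollifying $U_0-U_\infty$, cutting it off, and multiplying it by $1-1/j$. Convexity gives $E_F(U_0^j)\le E_F(U_0)$, and $\rho_0^j-\rho_0\to0$ in $H^{-1}$. Hence $\limsup E(U_0^j)\le E(U_0)$.

The solutions $U^j$ given by Step 1 satisfy \eqref{Linf} uniformly, and are equi-Lipschitz in $H^{-2}$ on $[0,\infty)$. The compactness argument above applies on compact subsets of $\{t>0\}$. The limit satisfies (ii), (iii), $U(0)=U_0$ and $E(U(t))\le E(U_0)$. Property (i) follows as before. \qed

\end{document}
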